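\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\rr{{\mathbb R}}
\def\cc{{\mathbb C}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cD{{\mathcal D}}
\def\cV{{\mathcal V}}
\def\cR{{\mathcal R}}
\def\ch{{\mathfrak h}}
\def\cl{{\mathfrak l}}
\def\fb{{\mathfrak b}}
\def\bu{{\mathbf u}}
\def\bG{{\mathbf G}}
\def\i{{\rm i}}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\p{\partial}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\Esc{\cE_{\rm scatt}}
\def\jo{\langle\omega\rangle}

\begin{document}

\title[Massive Klein-Gordon fields on Kerr]{Asymptotic completeness for the massive Klein-Gordon equation on subextremal Kerr black holes}
\author{Claude}
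\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Klein-Gordon equation
\[
(\Box_g-m^2)\phi=0,\quad m>0,
\]
outside a Kerr black hole of any subextremal angular momentum, for fields with an arbitrary fixed azimuthal number. In general no positive energy is conserved, waves are amplified by superradiance, and some modes grow exponentially.

For all masses outside a countable set we classify the finite energy solutions. The energy space is the topological direct sum of the closed span of the growing modes, the closed span of the decaying modes, and the space of bounded solutions. Each bounded solution is asymptotic to a wave at the horizon plus a logarithmically modified wave at infinity, and the wave operators are isomorphisms. The number of growing modes is not assumed to be finite.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Massive fields outside a rotating black hole}
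Let $g$ be the Kerr metric with parameters $|a|<M$. We study the solutions of
\begin{equation}\label{kg}
(\Box_g-m^2)\phi=0,\quad m>0,
\end{equation}
in the exterior $r>r_+$, with angular dependence $\e^{\i n\varphi}$. They behave like charged fields in an electric potential with two different limits: $\omega_+=an/(2Mr_+)$ at the horizon and $0$ at infinity.

Waves with frequency between $0$ and $\omega_+$ are amplified by the black hole. Those with frequency in $]-m,m[$ cannot escape, and so can be amplified repeatedly. Shlapentokh-Rothman \cite{S1} proved that this produces exponentially growing solutions of finite energy. When $m<|\omega_+|$, Detweiler's computation \cite{De} predicts infinitely many of them, with frequencies accumulating at the mass threshold.

We determine the large time behavior of all finite energy solutions. In particular we show that the modes account for all possible growth.

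\subsection{Scattering theory}
G\'erard \cite{Ge} proved asymptotic completeness for Klein-Gordon equations whose energy has finitely many negative directions, using definitizable operators on Krein spaces. He singled out potentials with two different limits as a harder problem. These were studied in one dimension by Bachelot \cite{Ba2}.

Georgescu, G\'erard and H\"afner \cite{GGH} then developed a superradiant scattering theory for manifolds with two asymptotically hyperbolic ends. In their setting there are finitely many complex eigenvalues, and the weighted resolvent continues meromorphically across the real axis. They obtained completeness on De Sitter Kerr for small $a$ and fixed $n$.

For (\ref{kg}) itself, completeness is known for $a=0$ by Bachelot \cite{Ba1}, and for non-superradiant modes by H\"afner \cite{H}. For $m=0$, where no mode grows, Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS} gave a full scattering theory for $|a|<M$, uniform in $n$. We know of no completeness result for (\ref{kg}) that includes superradiance.

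We use three tools. The first is a positive, almost conserved energy. It passes from the Killing field of the horizon to $\p_t$ at a radius that \emph{depends on the angular momentum $\ell$}, namely $r-r_+\sim\ell^{-2}$. There the Green's function is controlled by the reflection coefficient alone, and the stable timelike orbits do no harm.

The second is an explicit bound on this coefficient, uniform in $\ell$ and up to the mass threshold. It is a quantitative form of Whiting's mode stability argument \cite{W,S2}, in the Fourier formulation of Petersen and Vasy \cite{PV}. It was already remarked in \cite{S1} that outgoing real modes with $|\omega|>m$ can be excluded.

The third is a G\aa rding inequality which lets us lose a factor $\e^{C|\omega|}$ in the resolvent estimates. No analysis of the photon region is then needed.

The passage from resolvent bounds to bounded evolution is in the spirit of Kato's smoothness theory \cite{K}. Our use of Blaschke products follows the classical completeness criterion for eigenvectors of contractions \cite{NF}.

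\subsection{Description of the results}
We fix any $|a|<M$ and any $n\in{\mathbb Z}$. We exclude the mass $m=|\omega_+|$ and a discrete set of larger masses, for which a time-periodic bound state exists. Thm.~\ref{th1} splits the energy space as
\[
\cE=\cE_+\oplus\cE_-\oplus\Esc .
\]
Here $\cE_+$ and $\cE_-$ are the closed spans of the growing and decaying modes, and the evolution is uniformly bounded on $\Esc$. Thm.~\ref{th2} constructs the wave operators and shows that their range is $\Esc$. Hence every solution either tends to infinity in norm or scatters, and the modes decide which case occurs (Corollary \ref{cor}).

\subsection{Some open problems}
As in \cite{GGH}, our constants depend on $n$, and we do not prove estimates uniform in $n$. We also leave open the excluded masses and the extremal case $|a|=M$.

\subsection{Plan of the paper}
Sect.~\ref{s2} contains the setting and Sect.~\ref{s3} the results. In Sect.~\ref{s4} we prove the energy and resolvent estimates, and in Sect.~\ref{s5} the propagation estimates. The wave operators are treated in Sect.~\ref{s6} and the modes in Sect.~\ref{s7}. Two technical lemmas are proved in the Appendix.

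\subsection{Notation}
Scalar products $(\cdot|\cdot)$ are antilinear in the first variable. We write $u(t)=\int\e^{-\i\omega t}\hat u(\omega)\d\omega$, $\jo=(1+\omega^2)^{1/2}$ and $\cc_\pm=\{\pm\Im z>0\}$. Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $M,a,m,n$ and on the parameters $Y,\delta$ introduced below.

\section{The Klein-Gordon equation on Kerr}\label{s2}
\subsection{The reduced equation}
Let $r_+$ be the larger root of $\Delta=r^2-2Mr+a^2$. Set
\[
\varpi=r^2+a^2,\quad w=\frac{\Delta}{\varpi^2},\quad v=\frac{an}{\varpi},\quad \omega_+=v(r_+),\quad \kappa=\frac{r_+-M}{\varpi(r_+)},
\]
and define $x\in\rr$ by $\d x/\d r=\varpi/\Delta$. Let $\cl\subset L^2(S^2)$ be the space of functions with dependence $\e^{\i n\varphi}$, with its basis of spherical harmonics $e_\ell$, $\ell\geq|n|$. We set $Le_\ell=(\ell+1)e_\ell$ and $\ch=L^2(\rr_x;\cl)$.

For $\phi=\varpi^{-1/2}u$ in Boyer-Lindquist coordinates, (\ref{kg}) reads $P(\i\p_t)u=0$, where
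\begin{align*}
P(z)&=-\p_x^2+V_0-(z-v)^2+w\big(m^2r^2+\Lambda(z)\big),\\
\Lambda(z)&=-\Delta_{S^2}-2anz+a^2z^2\sin^2\theta+a^2m^2\cos^2\theta,
\end{align*}
and $V_0=\varpi^{-1/2}\p_x^2\varpi^{1/2}=O(w)$. We always write $\sigma=z-\omega_+$, or $\sigma=\omega-\omega_+$ for real frequencies, and $D_t=\i\p_t-\omega_+$. Then
\[
P(z)=H+2\sigma b-\sigma^2s^2,\qquad H=-\p_x^2-w\Delta_{S^2}+V,
\]
with $s^2=1-a^2w\sin^2\theta\geq\frac12$ and
\begin{equation}\label{coef}
b=v-\omega_++O(w),\qquad V=m^2wr^2-(v-\omega_+)^2+O(w).
\end{equation}
In particular $|b|+|V|\lesssim wr^2\simeq\min(\Delta,1)$. Each of $s^2,b,V$ is the sum of a function of $x$ and a constant times $w\cos^2\theta$.

\subsection{The energy space}
Let $\dot\ch^1$ be the completion of the smooth compactly supported functions for
\[
\|u\|_1^2=\|\p_xu\|^2+\|w^{1/2}Lu\|^2+\|w^{1/2}ru\|^2 .
\]
The \emph{energy space} is $\cE=\dot\ch^1\oplus\ch$, the analog of the homogeneous energy space of \cite{GGH}. We denote by $\cD\subset\cE$ the dense subspace of smooth, compactly supported data with finitely many spherical harmonics. The pair $(u,D_tu)$ evolves by
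\[
U(t)=\e^{-\i tB},\qquad B=\omega_++\begin{pmatrix}0&1\\ s^{-2}H&2s^{-2}b\end{pmatrix}.
\]
For large $C$ the form $\|sf_1\|^2+(f_0|(H+Cwr^2)f_0)$ is equivalent to $\|f\|^2$. For this form, $B$ is a bounded perturbation of a selfadjoint operator. Thus $U(t)$ is a strongly continuous group, with $\|U(t)\|\leq C\e^{C|t|}$. It preserves the bounded, in general indefinite, form
\[
h[f,g]=(sf_1|sg_1)+(f_0|Hg_0).
\]
The equation $(B-z)g=f$ is equivalent to
\begin{equation}\label{res}
g_1=\sigma g_0+f_0,\qquad P(z)g_0=F_f(z):=s^2(f_1+\sigma f_0)-2bf_0 .
\end{equation}
Complex conjugation of the profile in $(x,\theta)$ reverses time: $\overline{U(t)f}=U(-t)\bar f$. We use this to treat only one sign in statements involving $\pm$.

\subsection{Assumptions}
We assume throughout:
\[
{\rm(A1)}\quad m\neq|\omega_+|,\qquad\qquad {\rm(A2)}\quad u\in\dot\ch^1,\ Hu=0\ \Rightarrow\ u=0 .
\]
Condition (A2) says that $h$ is non-degenerate. If it fails, $B$ has an eigenvector for the eigenvalue $\omega_+$, which gives a bounded solution that does not scatter. So (A2) is necessary for our results.

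\begin{proposition}
{\rm(A2)} holds if $m<|\omega_+|$. The masses $m>|\omega_+|$ for which it fails form a bounded discrete subset of $]|\omega_+|,+\infty[$.
\end{proposition}
\begin{proof}
Let $m<|\omega_+|$ and $Hu=0$. The components of $u$ in an eigenbasis of $\Lambda(\omega_+)$ solve ordinary differential equations which are oscillatory at $+\infty$. They are square integrable there, hence zero.

If $m>|\omega_+|$, then $H+Cw$ is coercive on $\dot\ch^1$ for large $C$, by (\ref{coef}). The form $w$ is compact on $\dot\ch^1$; at the horizon use $\|u(x)\|_\cl^2\lesssim\langle x\rangle\|u\|_1^2$. So $H$ is a Fredholm family, analytic in $m$ and coercive for large $m$. We apply the analytic Fredholm theorem.
\end{proof}

\section{Main results}\label{s3}
\subsection{Bound and scattering states}
We set
\[
\cE_\pm=\{f:\lim_{t\to\mp\infty}U(t)f=0\},\qquad \Esc=\{f:\sup_{t\in\rr}\|U(t)f\|<\infty\}.
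\]
\begin{theorem}\label{th1}
Assume {\rm(A1), (A2)}. Then:
\begin{enumerate}
\item the three spaces are closed and $\cE=\cE_+\oplus\cE_-\oplus\Esc$. The operators $U(t)$ are uniformly bounded on $\Esc$ for $t\in\rr$, and on $\cE_\pm$ for $\mp t\geq0$;
\item if $f\in\cE_\pm\setminus\{0\}$, then $\|U(t)f\|\to\infty$ as $t\to\pm\infty$;
\item $\Esc$ is the $h$-orthogonal of $\cE_{\rm pp}:=\cE_+\oplus\cE_-$;
\item $\cE_\pm$ is the closed span of the generalized eigenvectors of $B$ with eigenvalues in $\cc_\pm$.
\end{enumerate}
\end{theorem}
We denote the corresponding projections by $\Pi_+,\Pi_-,\Pi_0$.

\subsection{Existence and completeness of wave operators}
For $|\omega|>m$ let
\[
k={\rm sgn}(\omega)(\omega^2-m^2)^{1/2},\qquad \beta=Mm^2/k .
\]
Let $\cH$ be the Hilbert space of pairs $g=(g_H,g_\infty)$ of $\cl$-valued functions of $\omega$, with norm
\[
\|g\|^2=\int_\rr\sigma^2\|g_H\|^2\d\omega+\int_{|\omega|>m}\omega k\|g_\infty\|^2\d\omega .
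\]
To $g$ we associate a free wave at the horizon and a Dollard-modified wave at infinity:
\begin{align*}
p_H^\pm(t,x)&=\int_\rr\e^{-\i\omega t\mp\i\sigma x}\sigma g_H\,\d\omega,\\
p_l^\pm(t,x)&=\int_{|\omega|>m}\e^{-\i\omega t\pm\i(kx+\beta\log|t|)}\sigma^lg_\infty\,\d\omega,\quad l=0,1 .
\end{align*}
\begin{definition}\label{data}
A curve $(u_0(t),u_1(t))$ in $\cE$ has \emph{data $g$ at $\pm\infty$} if, as $t\to\pm\infty$,
\begin{multline*}
\|\p_xu_0\pm\i p_H^\pm\|_{L^2(x<0)}+\|u_1-p_H^\pm\|_{L^2(x<0)}\\
+\|u_0-p_0^\pm\|_{H^1(x>0;\cl)}+\|u_1-p_1^\pm\|_{L^2(x>0)}+\|w^{1/2}Lu_0\|\to0 .
\end{multline*}
\end{definition}
The profiles are bounded in these norms by $C\|g\|$, uniformly in $t$, and they leave every compact set. By Plancherel's formula, a curve $\bu$ with data $g$ therefore satisfies
\begin{equation}\label{lim}
\lim_{t\to\pm\infty}\|\bu(t)\|\simeq\|g\| .
\end{equation}
\begin{theorem}\label{th2}
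Assume {\rm(A1), (A2)}. Then:
\begin{enumerate}
\item for each $g\in\cH$ there is a unique $\Omega^\pm g\in\Esc$ such that $U(t)\Omega^\pm g$ has data $g$ at $\pm\infty$;
\item the wave operators $\Omega^\pm:\cH\to\Esc$ are bounded with bounded inverses, and $U(t)\Omega^\pm=\Omega^\pm\e^{-\i t\omega}$;
\item $h[\Omega^\pm g,\Omega^\pm g]=4\pi\int\sigma^2\|g_H\|^2\d\omega+4\pi\int_{|\omega|>m}\sigma k\|g_\infty\|^2\d\omega$.
\end{enumerate}
\end{theorem}
So the restriction of $B$ to $\Esc$ is similar to a selfadjoint operator with absolutely continuous spectrum, and the scattering operator $(\Omega^+)^{-1}\Omega^-$ is an isomorphism. In (3) the weight $\sigma k$ is negative on the superradiant frequencies. The two theorems give at once:

\begin{corollary}\label{cor}
Let $f\in\cE$. If $h[f,e]=0$ for all generalized eigenvectors $e$ with eigenvalues in $\cc_-$, then $U(t)f$ has data $(\Omega^+)^{-1}\Pi_0f$ at $+\infty$. Otherwise $\|U(t)f\|\to\infty$ as $t\to+\infty$.
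\end{corollary}

\section{Technical estimates}\label{s4}
\subsection{Energy estimates}
The operator
\[
y=\Delta L^2
\]
acts on the $\ell$-th component as the function $y_\ell(x)=(\ell+1)^2\Delta$. Statements about supports in $y$ are understood component by component. For $Y\geq1$ we set
\[
\alpha_Y=y^{1/2}1_{\{y\leq Y\}},\qquad A_Yf=\alpha_Y(f_0,\p_xf_0,f_1).
\]
On $\{y\leq Y\}$, $r$ is bounded and $wL^2\simeq y\simeq\p_xy$, uniformly in $\ell$. Moreover
\begin{equation}\label{hardy}
\|\alpha_Yu\|+\|1_{\{y\geq1/9\}}u\|\lesssim\|u\|_1 .
\end{equation}
Multiplication by $\cos^2\theta$ changes $\ell$ by at most $2$, hence $y$ by a factor at most $9$.

Let $\chi_0$ be smooth, with $0\leq\chi_0\leq1$, $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty[$. We set $\chi=\chi_0(y)$ and $\tilde\chi=1-\chi$. These operators are bounded on $\cE$.

\begin{lemma}\label{energy}
There is $Y_0$ such that the following holds for $Y\geq Y_0$. Let $\bu\in C(\rr;\cE)$ tend to $0$ as $t\to-\infty$, and let
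\[
(B-\i\p_t)\bu=(0,s^{-2}\alpha_YF)+g .
\]
Then for $T\leq+\infty$
\[
\sup_{t<T}\|\bu(t)\|\lesssim\|A_Y\bu\|_{L^2(]-\infty,T[)}+\|F\|_{L^2(\rr;\ch)}+\|g\|_{L^1(\rr;\cE)} .
\]
\end{lemma}
\begin{proof}
Consider the bounded quadratic forms
\[
q[f]=2\Re(s^2f_1-bf_0|\tilde\chi f_0),\qquad E[f]=h[f,f]+\omega_+q[f]+C_0\|\alpha_{Y_0}f_0\|^2 .
\]
Completing the square and using (\ref{coef}), we get
\begin{align*}
E[f]={}&\|s(f_1+\omega_+\tilde\chi f_0)\|^2+\|\p_xf_0\|^2+O(\|w^{1/2}f_0\|^2)\\
&+\big(f_0\big|\big(-w\Delta_{S^2}+m^2wr^2-(v-\omega_+\chi)^2+C_0\alpha_{Y_0}^2\big)f_0\big).
\end{align*}
We have $(v-\omega_+\chi)^2\lesssim w+\tilde\chi r^{-4}$ and $-w\Delta_{S^2}+m^2wr^2\gtrsim w(L^2+r^2)$.

On $\{y\geq Y_0\}$ we have
\[
\frac{w(L^2+r^2)}{w+r^{-4}}\gtrsim\frac{Y_0+\Delta^2}{1+\Delta},
\]
which is as large as we wish if $Y_0$ is large. We fix such a $Y_0\geq18$. On $\{y\leq Y_0\}$ we have $w+\tilde\chi r^{-4}\lesssim y$. Hence $E[f]\simeq\|f\|^2$ if $C_0$ is large.

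For $f(t)=U(t)f$ with $f\in{\rm Dom}B$, one computes
\[
\frac{\d}{\d t}q[f]=\i(f_0|[H,\tilde\chi]f_0)-\i(f_1|[s^2,\tilde\chi]f_1)+2\Re\i(f_1|[b,\tilde\chi]f_0).
\]
Only $\p_x^2$ and $w\cos^2\theta$ contribute to the commutators. These are of order at most one in $\p_x$, with bounded coefficients supported in $\{1/9\leq y\leq18\}$. Therefore $|\frac{\d}{\d t}E[f]|\lesssim\|A_{Y_0}f\|^2$.

For the inhomogeneous equation, the two sources add terms bounded by
\[
2|(u_1+\omega_+\tilde\chi u_0|\alpha_YF)|\lesssim\|A_Y\bu\|\,\|F\|\qquad\text{and}\qquad C\|\bu\|\,\|g\| .
\]
We integrate in $t$. General data are handled by density.
\end{proof}

Let $\eta_\delta(t)=(4\pi\delta)^{-1/2}\e^{-t^2/4\delta}$ and $\Theta_\delta=\int\eta_\delta(t)U(t)\d t$. The operators $\Theta_\delta$ and $B\Theta_\delta$ are bounded, and $\Theta_\delta\to1$ strongly as $\delta\to0$.

\begin{lemma}\label{garding}
There is $\delta_0>0$ such that $\|f\|^2\lesssim|h[f,f]|+\|\Theta_{\delta_0}f\|^2$ on $\cE$.
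\end{lemma}
\begin{proof}
We have $\|f\|^2\lesssim|h[f,f]|+\|w^{1/2}rf_0\|^2$. The function $w^{1/2}r(U(t)f)_0$ has a time derivative of norm at most $C\e^{C|t|}\|f\|$ in $\ch$. Hence $\|w^{1/2}rf_0\|\leq\|\Theta_\delta f\|+C\delta^{1/2}\|f\|$, with $C$ independent of $\delta\leq1$. We take $\delta$ small.
\end{proof}

\subsection{Jost solutions}
For real $\omega$, the operator $\Lambda(\omega)$ has simple eigenvalues $\lambda_j(\omega)$, $j\geq|n|$, and orthonormal eigenfunctions $S_j(\omega)$. They are analytic in $\omega$; see Lemma \ref{sph} for further properties. On the $j$-th component, $P(\omega)$ acts as
\[
-\p_x^2+\cV_j,\qquad \cV_j=V_0-(\omega-v)^2+w(m^2r^2+\lambda_j).
\]
In the variable $r$, the equation $\psi''=\cV_j\psi$ has a regular singular point at $r_+$. For $\omega\neq\pm m$ it has an irregular singular point of rank one at infinity. The classical theory \cite{O} gives solutions, smooth in $\omega$, with
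\begin{align*}
\psi_H&=\e^{-\i\sigma x}\big(1+O(\e^{2\kappa x})\big),&&x\to-\infty,\\
\psi_\infty&=\e^{\i kx}(\omega x/k)^{\i\beta}\big(1+O(x^{-3/4})\big),&&x\to+\infty,\quad|\omega|>m .
\end{align*}
The remainder bounds also hold for derivatives in $x$ and $\omega$, locally uniformly in $\omega$. For $|\omega|<m$ we take for $\psi_\infty$ a real, exponentially decaying solution, smooth in $\omega$.

Let $W=\psi_H\psi_\infty'-\psi_H'\psi_\infty$ and $\rr^*=\rr\setminus\{m,-m,\omega_+\}$. If $\omega\in\rr^*$ and $W\neq0$, we define the \emph{reflection coefficient} $\cR$ by
\begin{equation}\label{refl}
\frac{\psi_\infty}{W}=\frac1{2\i\sigma}\big(\bar\psi_H+\cR\psi_H\big).
\end{equation}
The flux $\Im\bar\psi_\infty\psi_\infty'$ is constant. For $|\omega|<m$ this gives $W\neq0$ and $|\cR|=1$. For $|\omega|>m$ it gives $|\cR|^2=1-4k\sigma|W|^{-2}$.

\subsection{A bound on superradiance}
\begin{proposition}\label{whiting}
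Let $\omega\in\rr^*$, $\omega>m$, and $\nu=M(\omega+k)^2/k$. Then for all $j$
\begin{equation}\label{wb}
|W|^2\geq4k\,(1-\e^{-2\pi\nu})\,\frac{\sigma}{1-\e^{-2\pi\sigma/\kappa}} .
\end{equation}
Consequently $W\neq0$ on $\rr^*$, and for all $\omega\in\rr^*$ and all $j$
\[
|\cR|^2\leq1+\frac{\e^{2\pi|\omega_+|/\kappa}-1}{1-\e^{-8\pi Mm}} .
\]
\end{proposition}
\begin{proof}
The last statements follow from (\ref{wb}), the inequality $\nu\geq4Mm$ and the symmetry $(\omega,n)\mapsto(-\omega,-n)$.

To prove (\ref{wb}), set $\rho=r-M$, $d=r_+-M$, $\tau=\sigma/\kappa$ and $l(r)=2M\omega r-an$. Let $\vartheta$ be a real primitive of $l/\Delta$ in $r$. Set $\Psi=\e^{\i\vartheta}\varpi^{-1/2}\bar\psi_H$ for $r>r_+$, and $\Psi=0$ for $r<r_+$. With $D=-\i\p_r$, the radial equation becomes
\begin{equation}\label{heun}
\big(D\Delta D-Dl-lD-\omega^2\Delta-2\omega l+m^2r^2+\lambda_j\big)\Psi=0 .
\end{equation}
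Near the horizon, $\Psi$ equals $(\rho-d)_+^{\i\tau}$ times an analytic function of modulus $\varpi(r_+)^{-1/2}$ at $r_+$. Since $d\tau=l(r_+)$, the function $\Delta D\Psi-2l\Psi$ tends to $0$ at $r_+$. Hence (\ref{heun}) holds in $\mathcal S'(\rr)$. At infinity,
\[
\Psi=c_+\e^{\i k\rho}\rho^{-1+\i\nu}(1+\epsilon_+)+c_-\e^{-\i k\rho}\rho^{-1+\i(4M\omega-\nu)}(1+\epsilon_-),
\]
where $\epsilon_\pm$ are symbols of order $-1$ and $|c_+|=|W|/2k$.

Let $Z(\xi)=\int\e^{-\i\xi\rho}\Psi\,\d\rho$. It is holomorphic in $\cc_-$ and smooth on $]k,\infty[$. Using $\Delta=\rho^2-d^2$ and $D\rho^2D=\rho D^2\rho$, we transform (\ref{heun}) into
\[
-\big((\xi^2-k^2)Z'\big)'-\i(\tilde lZ)'-\i\tilde lZ'+pZ=0,\qquad \tilde l(\xi)=2M\omega\xi+M(2\omega^2-m^2),
\]
where $p$ is a real polynomial. The eigenvalue $\lambda_j$ enters only through $p$. Therefore
\[
J=(\xi^2-k^2)\Re(\bar Z\,\i Z')-\tilde l\,|Z|^2
\]
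is constant on $]k,\infty[$. We compute it at both ends.

As $\xi\to+\infty$, only the singularity of $\Psi$ at $\rho=d$ contributes. We get
\[
Z=c\,\Gamma(1+\i\tau)\e^{-\i d\xi}(\i\xi)^{-1-\i\tau}+O(\xi^{-2}),\qquad \i Z'=d\,Z+O(\xi^{-2}),
\]
with $|c|^2=\varpi(r_+)^{-1}$. Hence
\[
J=\kappa|\Gamma(1+\i\tau)|^2\e^{\pi\tau}=\frac{2\pi\sigma}{1-\e^{-2\pi\sigma/\kappa}} .
\]
Since $\tilde l(k)=k\nu$, the point $\xi=k$ is regular singular with exponents $0$ and $-\i\nu$. Near it,
\[
Z=c_0\big(1+O(\xi-k)\big)+c_1\big(\i(\xi-k)\big)^{-\i\nu}\big(1+O(\xi-k)\big).
\]
Take $\xi=k-\i\epsilon$ and use $\int_1^\infty\e^{-\epsilon\rho}\rho^{-1+\i\nu}\d\rho=\Gamma(\i\nu)\epsilon^{-\i\nu}+\i/\nu+o(1)$. The other terms of $\Psi$ give contributions that converge as $\epsilon\to0$, so $c_1=c_+\Gamma(\i\nu)$. Letting $\xi\downarrow k$, we obtain
\[
J=k\nu\big(\e^{\pi\nu}|c_1|^2-|c_0|^2\big)\leq\frac{2\pi k|c_+|^2}{1-\e^{-2\pi\nu}} .
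\]
Comparing the two values of $J$ gives (\ref{wb}).
\end{proof}

\subsection{Resolvent estimates}
For $\omega\in\rr^*$, the Green's functions are
\begin{equation}\label{green}
G_j^+(\omega;x,x')=-W^{-1}\psi_H(x_<)\psi_\infty(x_>),\qquad G_j^-=\overline{G_j^+},
\end{equation}
where $x_<=\min(x,x')$ and $x_>=\max(x,x')$. Let $x_j$ be the point where $y_j=1$.

\begin{lemma}\label{ode}
Given $Y$, there is $C$ such that for all $j$ and $\omega\in\rr^*$, on $\{\Delta\leq Y\}^2$,
\[
|G_j^\pm(\omega;x,x')|\leq C\mu_j(x)\mu_j(x'),\qquad \mu_j=\langle\log y_j\rangle\,\e^{C\sqrt{y_j}+C|\omega|}.
\]
Moreover $W(\omega_+)\neq0$ for all $j$.
\end{lemma}
\begin{proof}
Write $[\psi]=|\psi(x_j)|+|\psi'(x_j)|$.

\emph{Step 1: growth of solutions.} Let $\tilde y=(j+1+|\omega|)^2\Delta$. On $\{\Delta\leq Y\}$ we have $|\cV_j+\sigma^2|\lesssim\tilde y\simeq\p_x\tilde y$.

Where $\tilde y\geq1$, the quantity $|\psi'|^2+(\sigma^2+\tilde y)|\psi|^2$ has logarithmic derivative $O(\sqrt{\tilde y})$, for any solution $\psi$. Where $\tilde y\leq1$, we use Duhamel's formula for $\p_x^2+\sigma^2$, the bound $|\sigma^{-1}\sin\sigma t|\leq|t|$, and $\int_{\tilde y\leq1}\tilde y\langle\log\tilde y\rangle\d x\lesssim1$. Gronwall's lemma gives
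\[
|\psi(x)|\lesssim\mu_j(x)[\psi],\qquad[\psi_H]\lesssim\e^{C|\omega|}.
\]
It therefore suffices to prove
\begin{equation}\label{key}
[\psi_\infty]\lesssim\e^{C|\omega|}|W| .
\end{equation}
For $|\sigma|\geq\epsilon$, with any fixed $\epsilon>0$, this follows from (\ref{refl}) and Prop.~\ref{whiting}.

\emph{Step 2: $\sigma$ small and $j$ bounded.} By (A1) and continuity, it suffices to show that $W(\omega_+)\neq0$. If $|\omega_+|>m$, then $\psi_H$ is real at $\omega_+$, whereas $\psi_\infty$ has non-zero flux. If $|\omega_+|<m$ and $W(\omega_+)=0$, then $\psi_HS_j$ belongs to $\dot\ch^1$ and contradicts (A2).

\emph{Step 3: $|\sigma|\leq\epsilon$ with $\epsilon$ small, and $j$ large.} On $x\leq x_j$ we have $\cV_j+\sigma^2\simeq y_j\simeq\e^{2\kappa(x-x_j)}$. The function $\e^{\i\sigma x}\psi_H$ solves a Volterra equation with kernel
\[
\frac{\e^{2\i\sigma(x-x')}-1}{2\i\sigma}\,(\cV_j+\sigma^2)(x')=\big(x-x'+O(|\sigma||x-x'|^2)\big)(\cV_j+\sigma^2)(x').
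\]
Without the error term the kernel is positive, and the solution and its derivative are both $\simeq1$ at $x_j$. Hence, for small $\epsilon$ and uniformly in $j$,
\begin{equation}\label{left}
|\psi_H(x_j)|\simeq1,\qquad \zeta:=\psi_H'(x_j)/\psi_H(x_j)\ \text{ satisfies }\ \Re\zeta\simeq|\zeta|\simeq1 .
\end{equation}
Next, $(\omega-v)^2\leq2\epsilon^2+C\min(\Delta,1)$ and $\lambda_j\simeq j^2$. So there is $\epsilon_1>0$ such that
\begin{equation}\label{barrier}
\cV_j\gtrsim y_jr^{-4}\quad\text{for }x\geq x_j,\ r\leq\epsilon_1j .
\end{equation}
Let $N=|\psi_\infty|^2$, so that $N''=2|\psi_\infty'|^2+2\cV_jN$. We claim that $N'(x_j)\leq0$. Suppose not.

If $|\omega_+|<m$, then $\cV_j>0$ also for $r\geq\epsilon_1j$. So $N$ is increasing on $[x_j,\infty[$, which contradicts its decay.

If $|\omega_+|>m$, the flux gives $N|\psi_\infty'|^2\geq k^2\gtrsim1$. Hence $N''\gtrsim1$ on $[x_j,x_j+1]$, and $N(x_j+1)\gtrsim1$. By (\ref{barrier}), $N$ keeps increasing. It is multiplied by at least $\cosh(cj)$, $c>0$, on each dyadic interval in $r$ contained in $\{\Delta\geq1,\ r\leq\epsilon_1j\}$. Thus $N\geq\e^{c'j\log j}$ at $r=\epsilon_1j$, with $c'>0$. On the other hand
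\[
|\psi_\infty'|^2+(\omega^2-m^2wr^2)|\psi_\infty|^2
\]
tends to $2k^2$ at infinity, and has logarithmic derivative $O(j^2r^{-2})$ for $r\geq\epsilon_1j$. As $wr^2\leq1$, this gives $N\leq\e^{Cj}$ at $r=\epsilon_1j$. For large $j$ we have a contradiction, which proves the claim.

By the claim and (\ref{left}), $\Re\bar\psi_\infty(\zeta\psi_\infty-\psi_\infty')\gtrsim|\psi_\infty|^2$ at $x_j$. Since $|W|\simeq|\zeta\psi_\infty-\psi_\infty'|$ there, (\ref{key}) follows.
\end{proof}

\begin{proposition}\label{lap}
For $F$ supported in $\{y\leq Y\}$, set $G^\pm(\omega)F=\sum_jG_j^\pm(\omega)(S_j|F)_\cl\,S_j$. Then
\[
\|\alpha_YG^\pm(\omega)\alpha_Y\|_{B(\ch)}\leq C\e^{C|\omega|},\qquad\omega\in\rr^* .
\]
The partial sums obey the same bound and converge strongly. Moreover, if $P(\omega)u=F$, then
\begin{equation}\label{ell}
\|\alpha_Y\p_xu\|\lesssim\jo^2\|\alpha_{9Y}u\|+\|\alpha_YF\| .
\end{equation}
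\end{proposition}
\begin{proof}
On $\{y_\ell\leq Y\}$ we have $\sqrt{y_j}\leq\sqrt Y(1+|j-\ell|)$ and $|\log y_j-\log y_\ell|\leq2|j-\ell|$. Hence
\[
\|y_\ell^{1/2}\mu_j\|_{L^2(y_\ell\leq Y)}\lesssim\e^{C|\omega|+C|j-\ell|}.
\]
By Lemma \ref{sph} (2), the matrix $T_{\ell j}=|(e_\ell|S_j)|\,\|y_\ell^{1/2}\mu_j\|_{L^2(y_\ell\leq Y)}$ is $O(\e^{C|\omega|-|j-\ell|})$. By Lemma \ref{ode}, the $(\ell,\ell')$ block of $\alpha_YG^\pm\alpha_Y$ has norm at most $C\sum_jT_{\ell j}T_{\ell'j}$. Schur's test gives the first statements.

For (\ref{ell}), we apply $\|u'\|_{L^2(I)}\lesssim\|u\|_{L^2(I)}+\|u''\|_{L^2(I)}$ on unit intervals $I$ partitioning $\{y_\ell\leq Y\}$, and express $u''$ by the equation.
\end{proof}

\section{Propagation estimates}\label{s5}
\subsection{Bounded solutions of the inhomogeneous equation}
A \emph{wave packet} is a curve $\bu=(u,D_tu)$ with
\[
u(t,x)=\sum_{j\leq N}\int\e^{-\i\omega t}u_j(\omega,x)S_j(\omega)\,\d\omega .
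\]
Here the $u_j$ are smooth, vanish for $\omega$ outside a compact subset of $\rr^*$, and satisfy
\[
u_j=c_{j,H}^+\psi_H+c_{j,H}^-\bar\psi_H\ \text{ for }x\ll0,\qquad u_j=c_{j,\infty}^+\psi_\infty+c_{j,\infty}^-\bar\psi_\infty\ \text{ for }x\gg0 .
\]
By Lemma \ref{statphase}, a wave packet has data at $\pm\infty$, namely
\begin{equation}\label{gpm}
g^\pm=\Big(\sum_jc_{j,H}^\pm S_j,\ 1_{\{|\omega|>m\}}\sum_jc_{j,\infty}^\pm S_j\Big).
\end{equation}

\begin{proposition}\label{inh}
For $Y\geq Y_0$ there is $C$ with the following property. Let $F=\alpha_YF'$ with $\e^{C|\omega|}\hat F'\in L^2(\rr;\ch)$. Then there are curves $\bG^\pm F=(u^\pm,D_tu^\pm)\in C(\rr;\cE)$ such that:
\begin{enumerate}
\item $(B-\i\p_t)\bG^\pm F=(0,s^{-2}F)$, and $\bG^\pm F(t)\to0$ as $t\to\mp\infty$;
\item $\sup_t\|\bG^\pm F(t)\|\lesssim\|\e^{C|\omega|}\hat F'\|_{L^2}$;
\item the components of $\hat u^\pm(\omega)$ along each $e_\ell$ and each $S_j(\omega)$ are those of $G^\pm(\omega)\hat F(\omega)$, as distributions in $(\omega,x)$;
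\item $\bG^+F-\bG^-F$ is a uniform limit of wave packets solving $(B-\i\p_t)\bu=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume first that $\hat F$ is smooth, has compact support in $\rr^*\times\rr$, and has finitely many spherical harmonics. Let $Q_N(\omega)$ be the projection on the $S_j(\omega)$ with $j\leq N$, and let $\hat F_N=Q_N\hat F$. By Lemma \ref{sph} (3), $\hat F_N\to\hat F$ in $H^1(\rr_\omega;\ch)$. Hence $F_N\to F$ in $L^1(\rr_t;\ch)$.

The partial sums $\sum_{j\leq N}G_j^\pm(S_j|\hat F)S_j$ define wave packets $\bu_N^\pm$, which solve the equation with source $F_N$. By (\ref{green}) and (\ref{gpm}) they have data $0$ at $\mp\infty$, so they tend to $0$ there.

By Prop.~\ref{lap}, $A_Y\bu_N^\pm$ converges in $L^2(\rr_t)$. Lemma \ref{energy}, applied to $\bu_N^\pm-\bu_{N'}^\pm$, shows that $\bu_N^\pm$ converges in $\cE$, uniformly in $t$. The limit satisfies (1), (3) and (4). Applying Lemma \ref{energy} and Prop.~\ref{lap} to the limit gives (2).

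These sources are dense for the norm in (2). All four properties pass to the limit; for (3) we use Lemma \ref{ode} and Prop.~\ref{lap}, locally in $\omega$.
\end{proof}

\subsection{A smoothness estimate}
For $f\in\cD$, the source $F_f(\omega)$ of (\ref{res}) is supported in some set $\{y\leq Y'\}$. So $G^\pm(\omega)F_f(\omega)$ is well defined.

\begin{proposition}\label{smooth}
For all $Y\geq Y_0$ and $\delta>0$,
\[
\int\e^{-\delta\omega^2}\|\alpha_YG^\pm(\omega)F_f(\omega)\|^2\d\omega\lesssim\|f\|^2,\qquad f\in\cD .
\]
\end{proposition}
\begin{proof}
We write $f=\tilde\chi f+\chi f$ and treat the two parts separately.

\emph{Data supported in $\{y\geq1\}$.} Let $F=\alpha_YF'$ be as in the first part of the previous proof. Let $\bu=(u_0,u_1)$ be the solution given by $\bG^-$ for the source with Fourier transform $\e^{-\delta\omega^2/2}\hat F$. Then $\|\bu(0)\|\lesssim\|F'\|_{L^2}$. Since $G^-(\omega)$ is the formal adjoint of $G^+(\omega)$,
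\[
\int\e^{-\delta\omega^2/2}(\hat F|G^+F_f)\,\d\omega=\int(\hat u_0|F_f)\,\d\omega=(u_0(0)|s^2f_1-2bf_0)+(u_1(0)|s^2f_0).
\]
The functions built from $f$ are supported in $\{y\geq1/9\}$. By (\ref{hardy}), the right side is $O(\|\bu(0)\|\,\|f\|)$. The estimate follows by duality.

\emph{Data supported in $\{y\leq2\}$.} We compare with a free wave on a half-line. For each $\ell$, translate $x$ so that $y_\ell(0)=4$. On $x<0$ define
\[
\varphi_\ell(\omega,x)=-\sigma^{-1}\int_{-\infty}^0\sin(\sigma x_>)\,\e^{-\i\sigma x_<}(f_1+\sigma f_0)_\ell(x')\,\d x' .
\]
Then $(-\p_x^2-\sigma^2)\varphi=f_1+\sigma f_0$ and $\varphi_\ell(\omega,0)=0$. An integration by parts gives
\begin{align*}
\p_x\varphi_\ell={}&-\cos(\sigma x)\int_{-\infty}^x\e^{-\i\sigma x'}(f_1-\i f_0')_\ell\,\d x'\\
&+\i\e^{-\i\sigma x}\int_x^0\big(\sin(\sigma x')f_1+\cos(\sigma x')f_0'\big)_\ell\,\d x' .
\end{align*}
By Plancherel's formula, $\|\p_x\varphi_\ell(\cdot,x)\|_{L^2_\omega}\lesssim\|f_\ell\|$, and so $\|\varphi_\ell(\cdot,x)\|_{L^2_\omega}\lesssim|x|\,\|f_\ell\|$. As $y_\ell\simeq\e^{2\kappa x}$ on $x<0$, we obtain
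\begin{equation}\label{dal}
\int\big(\|\alpha_4\varphi\|^2+\|\alpha_4\p_x\varphi\|^2\big)\d\omega\lesssim\|f\|^2 .
\end{equation}
Let $\chi_1=\chi_0(y/2)$. Then $P(\omega)\chi_1\varphi=F_f+R$, where
\[
R=-[\p_x^2,\chi_1]\varphi+\big(P(\omega)+\p_x^2+\sigma^2\big)\chi_1\varphi+(1-s^2)(f_1+\sigma f_0)+2bf_0 .
\]
All the coefficients in $R$ are $O(\jo^2y)$. Hence $R=\alpha_{36}R'$, with
\[
\|R'\|\lesssim\jo^2\big(\|\alpha_4\varphi\|+\|\alpha_4\p_x\varphi\|+\|f\|\big).
\]
Each component $(S_j|\chi_1\varphi)$ vanishes for $x\gg0$ and is a multiple of $\e^{-\i\sigma x}$ for $x\ll0$. Since $W\neq0$, this implies $\chi_1\varphi=G^+(F_f+R)$. We conclude by Prop.~\ref{lap} and (\ref{dal}), because the Gaussian absorbs the factor $\e^{C|\omega|}$.
\end{proof}

\section{Existence and completeness of wave operators}\label{s6}
\subsection{Splitting of regularized data}
The spaces $\Esc$ and $\cE_\pm$ are complete for the norms
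\[
N_0(f)=\sup_{t\in\rr}\|U(t)f\|,\qquad N_\pm(f)=\sup_{\mp t\geq0}\|U(t)f\| .
\]
Let $\mathcal P\subset\Esc$ be the space of values at $t=0$ of the wave packets which solve the homogeneous equation.

\begin{proposition}\label{split}
For $\delta>0$ and $f\in\cE$, one can write $\Theta_\delta f=f^0+f^++f^-$ with $f^0\in\overline{\mathcal P}\cap\Esc$, $f^\pm\in\cE_\pm$ and
\[
N_0(f^0)+N_+(f^+)+N_-(f^-)\leq C_\delta\|f\| .
\]
\end{proposition}
\begin{proof}
The construction is linear, so we may assume $f\in\cD$. Let $\eta=\eta_\delta$ and
\begin{equation}\label{upm}
\hat F=\frac{\e^{-\delta\omega^2}}{2\pi\i}F_f(\omega),\qquad \bu^\pm=\bG^\pm F-(0,\i\eta f_0),
\end{equation}
where Prop.~\ref{inh} is used with a value of $Y$ depending on $f$. By (\ref{res}), $(\p_t+\i B)\bu^\pm=\eta f$. Also $\bu^\pm\to0$ as $t\to\mp\infty$.

Prop.~\ref{smooth}, (\ref{ell}) and (\ref{hardy}) give $\|A_{Y_0}\bu^\pm\|_{L^2}\lesssim\|f\|$. Lemma \ref{energy} then gives $\sup_t\|\bu^\pm(t)\|\lesssim\|f\|$, with a constant independent of $f$. Define $f^\pm$ by
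\begin{equation}\label{duh}
\begin{aligned}
\bu^+(t)&=\int_{-\infty}^t\eta(t')U(t-t')f\,\d t'-U(t)f^+,\\
\bu^-(t)&=-\int_t^{+\infty}\eta(t')U(t-t')f\,\d t'+U(t)f^- .
\end{aligned}
\end{equation}
The first integral is $O(\|f\|)$ for $t\leq0$ and tends to $0$ as $t\to-\infty$. Hence $f^+\in\cE_+$ and $N_+(f^+)\lesssim\|f\|$. The same argument applies to $f^-$. Finally
\[
U(t)(\Theta_\delta f-f^+-f^-)=\bu^+(t)-\bu^-(t)=\bG^+F(t)-\bG^-F(t).
\]
This is $O(\|f\|)$ uniformly in $t$, and Prop.~\ref{inh} (4) shows that $f^0\in\overline{\mathcal P}$.
\end{proof}

\subsection{Proof of Thm.~\ref{th1} (1), (2), (3)}
By Prop.~\ref{split}, the space $\cE'=\Esc+\cE_++\cE_-$ is dense. Conservation of $h$, with $t\to\mp\infty$, gives
\begin{equation}\label{orth}
h[\cE_\pm,\cE_\pm+\Esc]=0 .
\end{equation}
Suppose that $f\in\cE_+$ and that $U(t)f$ is bounded along a sequence $t\to+\infty$. Then also $h[f,\cE_-]=0$. So $f$ is $h$-orthogonal to $\cE'$, and $f=0$ by (A2). This proves (2). It also shows that the sum $\cE'$ is direct.

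Let $f=f^0+f^++f^-\in\cE'$ and $\Theta=\Theta_{\delta_0}$. As $\Theta$ preserves the three spaces, the decomposition of $\Theta f$ in Prop.~\ref{split} must be $\Theta f^0+\Theta f^++\Theta f^-$. Therefore
\[
N_0(\Theta f^0)+N_+(\Theta f^+)+N_-(\Theta f^-)\lesssim\|f\| .
\]
Since $h$ vanishes on $\cE_\pm$, Lemma \ref{garding} applied to $U(t)f^\pm$ gives $N_\pm(f^\pm)\lesssim\|f\|$. Hence $\|f^0\|\lesssim\|f\|$. Applying Lemma \ref{garding} again,
\[
N_0(f^0)^2\lesssim|h[f^0,f^0]|+N_0(\Theta f^0)^2\lesssim\|f\|^2 .
\]
By density and completeness, $\cE'=\cE$ and these bounds hold for all $f$. This proves (1). Statement (3) follows from (1), (\ref{orth}) and (A2). \qed

\subsection{Proof of Thm.~\ref{th2}}
Let $\cH_0$ be the dense subspace of $\cH$ whose elements are finite sums of terms $c(\omega)S_j(\omega)$ with $c\in C_0^\infty(\rr^*)$. Since $W\neq0$ on $\rr^*$, the coefficients $c_{j,H}^+$ and $c_{j,\infty}^+$ of a solution of the radial equation can be prescribed arbitrarily when $|\omega|>m$. When $|\omega|<m$, the coefficient $c_{j,H}^+$ of a multiple of $\psi_\infty$ can be prescribed, because $|\cR|=1$. So $g^+$ in (\ref{gpm}) defines a bijection from $\mathcal P$ to $\cH_0$. Let $\Omega^+$ be its inverse.

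By (\ref{lim}) and the uniform boundedness of $U(t)$ on $\Esc$, we have $\|\Omega^+g\|\simeq\|g\|$. So $\Omega^+$ extends to an isomorphism from $\cH$ to $\overline{\mathcal P}$. By Prop.~\ref{split}, $\overline{\mathcal P}$ contains $\Pi_0\Theta_\delta\cE$ for all $\delta$. Letting $\delta\to0$ gives $\overline{\mathcal P}=\Esc$.

The convergence in Def.~\ref{data} extends from $\cH_0$ to $\cH$ by the uniform bounds. Uniqueness follows from (\ref{lim}), and the intertwining property is clear on $\cH_0$. Finally, (3) is obtained by evaluating $h$ on the profiles, using $\d k=(\omega/k)\d\omega$ and $\sigma^2+k^2+m^2-\omega_+^2=2\omega\sigma$. \qed

\section{Completeness of the modes}\label{s7}
It remains to prove Thm.~\ref{th1} (4). The point is to show that nothing else is concentrated at the thresholds $\pm m$.

\subsection{Green's functions near the thresholds}
Fix $j$ and a compact interval $I\subset\rr$. The functions $\lambda_j$ and $S_j$ extend holomorphically near $I$. For $z\in\cc_+$ near $I$, we define $G_j(z)$ by (\ref{green}), using the solutions $\psi_H$ and $\psi_\infty$ which decay at $-\infty$ and $+\infty$. Away from $\pm m$ these are continuous up to $I$, where $W\neq0$.

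By a \emph{Blaschke product} we mean a product $\prod_l\frac{z-z_l}{z-\bar z_l}$, where $z_l\in\cc_+$, $\sum\Im z_l<\infty$, and the $z_l$ are bounded and accumulate at most at $\pm m$.

\begin{lemma}\label{blaschke}
There is a Blaschke product $\fb_j$ such that, for every $X$, the function $\fb_j(z)G_j(z;x,x')$ and its $x$-derivative are bounded for $z\in\cc_+$ near $I$, $x\leq X$ and $|x'|\leq X$.
\end{lemma}
\begin{proof}
By symmetry it suffices to work in a small half-disc $O=\{z\in\cc_+:|z-m|<\epsilon\}$. We choose $\epsilon$ so that $W$ has no zero on the boundary arc. The solution $\psi_H$ and its derivative are bounded for $z\in O$, $x\leq X$.

Since $|\Im\lambda_j(z)|\lesssim\Im z$, there is $X_0$ such that $\Im\cV_j<0$ for $z\in O$, $x\geq X_0$. Hence
\[
\Im(\bar\psi_\infty\psi_\infty')(X_0)=-\int_{X_0}^\infty\Im\cV_j\,|\psi_\infty|^2\d x>0 .
\]
We may therefore renormalize $\psi_\infty$ by $(\psi_\infty'+\i\psi_\infty)(X_0)=1$. Its Cauchy data at $X_0$ then have squared norm in $[\frac12,1]$. So $\psi_\infty(x)$ and $W$ are bounded and holomorphic in $O$, and continuous on $\overline O\setminus\{m\}$. By (\ref{key}), $|W|\gtrsim1$ on $\p O\setminus\{m\}$.

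We claim that $W(\omega)$ has a limit as $\omega\downarrow m$. For $\omega\in[m,m+\epsilon]$ and $x\geq X_0$, with $X_0$ large,
\[
K:=-\cV_j=k^2+2Mm^2r^{-1}+O(r^{-2})\gtrsim r^{-1},\qquad K'=O(r^{-2}),\quad K''=O(r^{-3}).
\]
Thus $K^{-1/4}(K^{-1/4})''=O(r^{-3/2})$, which is integrable uniformly in $\omega$. The Volterra equation of the Liouville-Green method gives a solution asymptotic to $K^{-1/4}\exp(\i\int_{X_0}^x\sqrt K)$. By dominated convergence its Cauchy data are continuous on $[m,m+\epsilon]$. It has flux $1$ and is proportional to $\psi_\infty$ for $\omega>m$. This proves the claim.

By Lindel\"of's theorem, a bounded holomorphic function with a limit along a boundary segment has the same non-tangential limit. Hence $|W(m+\i\tau)|\gtrsim1$ for small $\tau>0$.

The zeros of the bounded function $W$ define a Blaschke product $\fb_j$. The quotient $W/\fb_j$ is bounded in $O$, by the maximum principle applied to the partial products. So $-\log|W/\fb_j|$ is harmonic and bounded below, and has bounded boundary values outside $m$. By the Herglotz representation it is the sum of a bounded function and of $c\,\Im z/|z-m|^2$, with $c\geq0$. The bound on the vertical ray forces $c=0$. Thus $\fb_j/W$ is bounded, and the lemma follows.
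\end{proof}

\subsection{Proof of Thm.~\ref{th1} (4)}
Let $\mathcal M\subset\cE_+$ be the closed span of the generalized eigenvectors with eigenvalues in $\cc_+$. It suffices to show that $g=\Pi_+f\in\mathcal M$ for $f\in\cD$.

\emph{Step 1: preliminaries.} On $\cE_+\cap{\rm Dom}B$, Lemma \ref{garding} gives $\|Be\|\lesssim\|B\Theta_{\delta_0}e\|\lesssim\|e\|$. So $B$ is bounded on $\cE_+$. We fix $R$ larger than its norm and than $m$.

Let $\ch^1=\dot\ch^1\cap\ch$. For $z\in\cc_+$, the operator $P(z):\ch^1\to(\ch^1)^*$ is Fredholm. Indeed, at the two ends it differs by compact terms from the invertible operators
\[
-\p_x^2-w\Delta_{S^2}-\sigma^2\qquad\text{and}\qquad-\p_x^2-w\Delta_{S^2}+m^2-z^2,
\]
and gluing their inverses gives a parametrix. It is invertible for $z=\i\tau$ with $\tau$ large. So $P(z)^{-1}$ is meromorphic in $\cc_+$. By (\ref{res}) its poles are eigenvalues of $B$, and hence lie in $|z|<R$.

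\emph{Step 2: reduction to finitely many angular modes.} Let $\phi\in C_0^\infty(\cc)$ be equal to $1$ for $|z|\leq R$, with $\bar\p\phi$ vanishing to infinite order on $\rr$. Let $\d A$ be the area measure. With $Q_N(z)$ as in Lemma \ref{sph} (3), set
\[
\bu_N(t)=\frac1\pi\int_\cc\bar\p\phi(z)\,\e^{-\i zt}Q_N(z)(B-z)^{-1}g\,\d A .
\]
By Cauchy's formula and Lemma \ref{sph} (3), $\bu_N(0)\to g$ in $\cE$. It thus suffices to prove that $\bu_N(0)\in\mathcal M$ for each large $N$. By (\ref{res}) and the holomorphy of $Q_N$, $\bu_N$ has the form $(u_N,D_tu_N)$.

\emph{Step 3: a formula for $u_N$.} Define
\[
\Phi(z)=Q_N(z)P(z)^{-1}F_f(z)\ \text{ on }\cc_+,\qquad \Phi(\omega)=Q_N(\omega)G^+(\omega)F_f(\omega)\ \text{ on }\rr^*,
\]
and, for a function $\Psi$ of the same kind,
\[
\mathcal I(\Psi)(t)=\frac1\pi\int_{\cc_+}\bar\p\phi\,\e^{-\i zt}\Psi\,\d A-\frac1{2\pi\i}\int_\rr\phi\,\e^{-\i\omega t}\Psi\,\d\omega .
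\]
We claim that $u_N=\mathcal I(\Phi)$.

Let ${\bf k}(t)=U(t)(f-g)$ for $t>0$ and ${\bf k}(t)=-U(t)g$ for $t<0$. This curve is bounded. As $\cE$-valued distributions,
\[
2\pi\i\,\hat{\bf k}(\omega)=(B-\omega-\i0)^{-1}(f-g)+(B-\omega+\i0)^{-1}g ,
\]
where the two terms are holomorphic and $O(|\Im z|^{-1})$ in $\cc_+$ and $\cc_-$ respectively. In (\ref{duh}) we have $f^+=\Theta_\delta g$, so $\bu^+=\eta_\delta*{\bf k}$. By (\ref{upm}) and Prop.~\ref{inh} (3), the first component of $2\pi\i\,Q_N\hat{\bf k}$ equals $\Phi(\omega)$.

In the definition of $\bu_N$, we write $(B-z)^{-1}g=(B-z)^{-1}f-(B-z)^{-1}(f-g)$ on $\cc_+$. We apply Stokes' formula to the second term, and to the integral over $\cc_-$. The two boundary terms add up to the real integral in $\mathcal I(\Phi)$. This proves the claim.

\emph{Step 4: approximation by residues.} Near the real axis, $\Phi$ is a finite sum of terms given by the kernels $G_j(z)$, $j\leq N$, acting on compactly supported functions. Let $\fb=\prod_{j\leq N}\fb_j$. By Lemma \ref{blaschke}, $\fb\Phi$ is bounded near the real axis in each seminorm $\|\alpha_Y\cdot\|+\|\alpha_Y\p_x\cdot\|$. In particular $\Phi$ is bounded in these seminorms on $\rr^*\cap{\rm supp}\,\phi$ and on $\cc_+\cap{\rm supp}\,\bar\p\phi$.

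Let $\fb^{(p)}$ be $\fb$ with its first $p$ factors removed. Then $|\fb^{(p)}|\leq1$, and $\fb^{(p)}\to1$ locally uniformly on $\overline{\cc_+}\setminus\{\pm m\}$. The function $\fb^{(p)}\Phi$ has finitely many poles. By Stokes' formula,
\[
\mathcal I(\fb^{(p)}\Phi)(t)=-\sum{\rm Res}\,\big(\e^{-\i zt}\fb^{(p)}(z)\Phi(z)\big).
\]
Since $P(z)\Phi(z)=Q_N(z)F_f(z)$ is holomorphic, each residue solves $P(\i\p_t)u=0$. It is the product of $\e^{-\i z_0t}$, $z_0\in\cc_+$, and of a polynomial in $t$ with coefficients in $\ch^1$. Hence $\mathcal I(\fb^{(p)}\Phi)$ is the first component of $U(t)e^{(p)}$, for some $e^{(p)}\in\mathcal M$.

We now show that
\[
\|A_{Y_0}U(t)(e^{(p)}-e^{(p')})\|_{L^2(t<0)}\to0\qquad\text{as }p,p'\to\infty .
\]
For the real integral in $\mathcal I$, this follows from Plancherel's formula and dominated convergence. For $t\leq0$ we have $|\e^{-\i zt}|=\e^{-|t|\Im z}$. So the area integral is bounded by $C\langle t\rangle^{-1}$ times the supremum of $|\fb^{(p)}-\fb^{(p')}|$ on $\cc_+\cap{\rm supp}\,\bar\p\phi$, which tends to $0$.

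By Lemma \ref{energy} with $T=0$, the sequence $e^{(p)}$ converges in $\cE$ to some $e\in\mathcal M$. Also $\mathcal I(\fb^{(p)}\Phi)(t)\to u_N(t)$ in the above seminorms, for every $t$. Hence $\bu_N(0)=e\in\mathcal M$. \qed

\appendix
\section{Some technical results}
\subsection{Spheroidal harmonics}
\begin{lemma}\label{sph}
\begin{enumerate}
\item $|\lambda_j(\omega)-j(j+1)|\lesssim\jo^2$.
\item For every $p>0$ there is $C_p$ such that $|(e_\ell|S_j(\omega))|\leq\e^{C_p\jo-p|j-\ell|}$.
\item On any fixed disc in $\cc$, and for $N$ large, $Q_N(\omega)$ extends to a holomorphic family of projections $Q_N(z)$ commuting with $\Lambda(z)$. As $N\to\infty$, uniformly on the disc, $\|\p_zQ_N\|\to0$ and $Q_N(z)\to1$ strongly on $\cl$, on ${\rm Dom}L$ and on $\cE$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $\Lambda(\omega)+\Delta_{S^2}$ has norm $O(\jo^2)$ and changes $\ell$ by at most $2$. The min-max principle gives (1).

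Let $c_\ell=(e_\ell|S_j)$. Since $|\ell(\ell+1)-j(j+1)|\geq(\ell-j)^2$, the eigenvalue equation gives
\[
|c_\ell|\leq\e^{-2p}\max_{|\ell'-\ell|\leq2}|c_{\ell'}|\qquad\text{if }|\ell-j|\geq C_p'\jo .
\]
Iterating this inequality, with $|c_\ell|\leq1$, proves (2).

For (3), let $Q_N(z)$ be the Riesz projection of $\Lambda(z)$ for the circle $|\lambda|=(N+1)^2$. On this circle the resolvent of $-\Delta_{S^2}$ is $O((N+|\Im\lambda|)^{-1})$. So $Q_N(z)$ differs by $O(N^{-1})$ in norm from the projection on the $e_\ell$ with $\ell\leq N$. This gives strong convergence on $\cl$ and, by Cauchy's inequality, the bound on $\p_zQ_N$. Convergence on ${\rm Dom}L^2$ follows by commuting with $\Lambda(z)$. We get it on ${\rm Dom}L$ by interpolation, and on $\cE$ by dominated convergence.
\end{proof}

\subsection{Asymptotics of wave packets}
\begin{lemma}\label{statphase}
A wave packet has the data $g^\pm$ of {\rm(\ref{gpm})} at $\pm\infty$.
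\end{lemma}
\begin{proof}
Let $t\to+\infty$. We use repeated integration by parts in $\omega$. On bounded sets in $x$ this gives $O(t^{-\infty})$. For $x>0$, the part $|\omega|<m$ is $O(t^{-\infty}\e^{-cx})$.

For $x\ll0$, the terms in $\bar\psi_H$ are $O((t+|x|)^{-\infty})$. The terms in $\psi_H$ give the horizon profile, with an error $O(\e^{2\kappa x}\langle t+x\rangle^{-\infty})$. Both errors tend to $0$ in $L^2(x<0)$.

For $x\gg0$ and $|\omega|>m$, the terms in $\bar\psi_\infty$ are $O((t+x)^{-\infty})$. The same holds for the terms in $\psi_\infty$ and for the profiles, outside a region $ct\leq x\leq Ct$. Inside this region, the remainder $O(x^{-3/4})$ contributes $O(t^{-1/4})$ in $L^2$.

Set $\lambda=\omega x/(kt)$. The difference between the leading term and the profile has an amplitude containing the factor $t^{\i\beta}(\lambda^{\i\beta}-1)$. The phase $kx-\omega t$ has $\omega$-derivative $t(\lambda-1)$, and $(\lambda^{\i\beta}-1)/(\lambda-1)$ is smooth. One integration by parts gives $O(t^{-1}\log t)$ pointwise, hence $O(t^{-1/2}\log t)$ in $L^2$.

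The same estimates apply to $\p_xu$, $D_tu$ and $Lu$. Since $w\to0$ at both ends, we also get $\|w^{1/2}Lu\|\to0$.
\end{proof}

\end{document}
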